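\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\title[Harnack inequality for equations of the Monge-Amp\`ere type]{Harnack inequality for generalized solutions to equations of the Monge-Amp\`ere type with measurable data}
\author{Claude}
\date{Autonomous unpublished manuscript}

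\begin{document}

\begin{abstract}
We prove a Harnack inequality and a H\"older estimate for the difference of two generalized solutions of $g(\nabla u)\det D^2u=f$, where $f$ and $g$ are only measurable and bounded between positive constants. The strong maximum principle follows, which answers a question of Jian and Tu. The Harnack inequality extends to general transport costs and to generated Jacobian equations, as soon as one of the two transport maps is H\"older continuous. As applications, we show that the entire solutions form a set of finite dimension, and we treat Minkowski type problems with two measurable densities. The method also gives the divergence form counterpart of the Caffarelli--Guti\'errez theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a uniformly elliptic equation in divergence form with measurable coefficients, Hopf's barriers are not available. The strong maximum principle is instead a consequence of the theory of De Giorgi, Nash and Moser \cite[Chapter 8]{GT}. In this paper we develop the corresponding theory for the equation of optimal transportation,
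\begin{equation}\label{eq:fg}
g(\nabla u)\det D^2u=f(x),\qquad 0<\lambda\le f,g\le\Lambda ,
\end{equation}
in a convex open set $\Omega\subset\R^n$, $n\ge2$, with Borel functions $f$ and $g$. The object of study is the difference $u-v$ of two convex generalized solutions.

The linearization of \eqref{eq:fg} at a solution $v$ is, formally,
\begin{equation}\label{eq:lin}
\dv\big(g(\nabla v)\,(\cof D^2v)\,\nabla h\big)=0 .
\end{equation}
If $g$ is constant, this is also an equation in nondivergence form, for which Caffarelli and Guti\'errez \cite{CG} proved the Harnack inequality. Their theorem is the standard tool for comparing solutions of $\det D^2u=f$; see \cite{CL,LL,JLTT}. Jian and Tu \cite{JT} built barriers from affine deformations of $v$, and proved the strong maximum principle at strictly convex points when $g$ is Lipschitz. The Legendre transform then covers the case where $f$ is Lipschitz. They left open the case where both densities are merely bounded and positive \cite[Remark 3.6]{JT}. In that case \eqref{eq:lin} has no nondivergence form. The classical theory of degenerate equations in divergence form \cite{T1} does not apply either: given $p>1$, Wang's examples \cite{W} show that $D^2v$ need not belong to $L^p_{loc}$.

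We allow degenerate right hand sides, and consider
\begin{equation}\label{eq:gmu}
g(\nabla u)\det D^2u=\mu,\qquad \lambda\le g\le\Lambda,
\end{equation}
where $\mu$ is a doubling measure (Definition \ref{def:doubling}). A convex function $u$ is a generalized solution if $\int_{\partial u(E)}g\,dy=\mu(E)$ for all Borel sets $E\subset\Omega$. For $\mu=f\,dx$, this is the same as $\det D^2u=f/g(\nabla u)$ in the sense of Aleksandrov.

\begin{Theorem}\label{thm:harnack}
Let $u$ and $v$ be generalized solutions of \eqref{eq:gmu}, with $g$ measurable and $\mu$ doubling. Let $S_s$ be the section of $v$ at $x_0$ of height $s$, and suppose that $S_t\Subset\Omega$. There are positive constants $\delta,\kappa,C$, depending only on $n,\lambda,\Lambda$ and the doubling constant, such that the following holds.
\begin{enumerate}
\item[(i)] If $u\ge v$ in $S_t$ and $\inf_{S_{t/2}}(u-v)\le\delta t$, then
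\[\sup_{S_{t/2}}(u-v)\le C\inf_{S_{t/2}}(u-v).\]
\item[(ii)] Without any assumption on the sign or the size of $u-v$,
\[\osc_{S_s}(u-v)\le C(s/t)^{\kappa}\osc_{S_t}(u-v)\qquad\text{for }0<s\le t .\]
\end{enumerate}
\end{Theorem}

The condition on the infimum in (i) is necessary even for quadratic polynomials; see Example \ref{ex:small}.

For the strong maximum principle we include the lower order terms of \cite{JT}:
\begin{equation}\label{eq:FG}
G(\nabla u,u^*\circ\nabla u)\det D^2u=F(x,u)\,\mu .
\end{equation}
Here $u^*$ is the Legendre transform. The functions $F$ and $G$ are Borel, take values in $[\lambda,\Lambda]$, and are Lipschitz in their last variable, locally uniformly in the others. No continuity in $x$ or in $\nabla u$ is assumed. A convex function $u$ is a solution if $\int_{\partial u(E)}G(y,u^*(y))\,dy=\int_EF(x,u)\,d\mu$ for all Borel sets $E$, and a supersolution if this holds with $\le$. We call $x_0$ a strictly convex point of $u$ if $u$ is affine on no segment with endpoint $x_0$.

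\begin{Theorem}\label{thm:smp}
Let $\mu$ be doubling, let $v$ be a solution of \eqref{eq:FG}, and let $u\ge v$ be a supersolution. If $u(x_0)=v(x_0)$ at a strictly convex point $x_0$ of $u$ or of $v$, then $u=v$ near $x_0$. If moreover $\mu$ is the Lebesgue measure, then $u\equiv v$ in $\Omega$.
\end{Theorem}

The case $G=g(\nabla u)$, $F=f(x)$, $\mu=dx$ answers the question of Jian and Tu.

Theorem \ref{thm:harnack} is scale invariant, so it also gives information at infinity. By the theorem of J\"orgens, Calabi and Pogorelov, the entire convex solutions of $\det D^2u=1$ are quadratic polynomials, and they form a family of dimension $n(n+3)/2$. Classification theorems are also known for periodic right hand sides \cite{CL,LL,JLTT}. For a general $f$ between two positive constants, Chou and Wang \cite{CW} constructed infinitely many entire solutions. No explicit description can be expected there, but the family is still finite dimensional.

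\begin{Theorem}\label{thm:entire}
Let $\E$ be the set of convex generalized solutions of \eqref{eq:fg} in $\R^n$.
\begin{enumerate}
\item[(i)] If $u,v\in\E$ and $u-v$ is bounded from below, then $u-v$ is constant.
\item[(ii)] There is $N=N(n,\lambda,\Lambda)$ such that, for every $R>0$, the subset $\{u|_{\overline B_R}:u\in\E\}$ of $C(\overline B_R)$ has Hausdorff dimension at most $N$.
\end{enumerate}
\end{Theorem}

We have not found (ii) in the literature even for $g\equiv1$.

These results come from a single estimate, which uses neither convexity nor affine invariance. We state it for generated Jacobian equations \cite{T2,GK}. Let $X\subset\R^n$ be compact, let $Y\subset\R^n$ be a bounded Lipschitz domain, let $Y'$ be a bounded open neighborhood of $\overline Y$, and let $J$ be an interval. Fix $L\ge\max\{1,\diam X\}$. We consider a function $\phi(x,y,z)$ on $X\times Y'\times J$ such that
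\begin{gather}
\phi,\ D_y\phi,\ \phi_z\ \text{ are $L$-Lipschitz},\qquad -L\le\phi_z\le-1/L,\label{eq:phi1}\\
|x-x'|\le L|\phi(x,y,z)-\phi(x',y,z')|+L|D_y\phi(x,y,z)-D_y\phi(x',y,z')| .\label{eq:phi2}
\end{gather}
For a continuous function $u:X\to J$, put
\[u^\phi(y)=\max_{x\in X}\phi(x,y,u(x)).\]
This function is Lipschitz. Where it is differentiable, the maximum is attained at only one point $T_u(y)$, by \eqref{eq:phi2}. We define a measure on $X$ by
\[\M_gu(E)=\int_{Y\cap T_u^{-1}(E)}g\,dy .\]
For $\phi=x\cdot y-z$ we have $T_u=\nabla u^*$, and $\M_gu$ is the left side of \eqref{eq:gmu}. The choice $\phi=-c(x,y)-z$ gives optimal transportation with a twisted, nondegenerate cost $c$. Nonlinear dependence on $z$ occurs in near-field optics.

\begin{Theorem}\label{thm:main}
Let $u\ge v$ be continuous functions from $X$ to $J$, and put $H=v^\phi-u^\phi\ge0$. Assume that $T_v$ extends to $Y'$ with $|T_v(y)-T_v(y')|\le L|y-y'|^\alpha$, where $0<\alpha<1$. Given $x_0\in X$ and $R>0$, let
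\[Z_\rho=\{y\in Y:\ |T_v(y)-x_0|<\rho R\},\]
and assume that $Z_1\neq\emptyset$ and that $Z_3$ is connected. Let $g_1,g_2:Y\to[\lambda,\Lambda]$ be measurable, with $|g_1-g_2|\le LH+\varepsilon$ for some $\varepsilon\ge0$. There are positive constants $p,\delta_*,C$, depending only on $\lambda,\Lambda,L,\alpha,R,Y,Y'$, such that the following holds.
\begin{enumerate}
\item[(i)] If $\M_{g_1}u\le\M_{g_2}v$ on $X\cap B_{4R}(x_0)$, then
\[\Big(\int_{Z_1}H^p\,dy\Big)^{1/p}\le C\big(\inf_{Z_1}H+\varepsilon\big).\]
\item[(ii)] If $\M_{g_1}u=\M_{g_2}v$ on $X\cap B_{4R}(x_0)$ and $u-v\le\delta_*$ on $X$, then
\[\sup_{Z_1}H\le C\big(\inf_{Z_1}H+\varepsilon\big).\]
\end{enumerate}
\end{Theorem}

Since $L^{-1}(u-v)\circ T_u\le H\le L\,(u-v)\circ T_v$, these are Harnack inequalities for $u-v$. Nothing is assumed about the regularity of $T_u$, and no separate assumption is made on the measure $\M_{g_2}v$. The sets $Z_\rho$ may reach $\partial Y$, so the theorem contains boundary estimates for the second boundary value problem.

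No curvature condition is imposed on $\phi$. The H\"older hypothesis is of the kind supplied by the known regularity theorems: see \cite{FKM,GK} under the weak Ma--Trudinger--Wang condition, and \cite{DF} for general costs and continuous densities, outside a closed null set. The hypothesis cannot be dropped (Example \ref{ex:pog}); we do not know whether continuity of $T_v$ would suffice. For $C^{1,1}$ solutions and $C^1$ densities, $u-v$ solves a uniformly elliptic equation, and the classical theory applies; this is the setting of \cite{R}.

The general form of Theorem \ref{thm:main} is what we use in convex geometry. For a convex body $K\subset\R^{n+1}$ with the origin in its interior, let $\rho_K$, $h_K$ and $\boldsymbol\alpha_K$ be the radial function, the support function and the radial Gauss image. On a connected open set $\omega\subset\mathbb S^n$, consider the equation
\begin{equation}\label{eq:gauss}
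\int_{\boldsymbol\alpha_K(E)}G(\xi,h_K(\xi))\,d\xi=\int_EF(\theta,\rho_K(\theta))\,d\theta\qquad\text{for all Borel sets }E\subset\omega .
\end{equation}
We assume that $F$ and $G$ are Borel and that, on compact subsets of $\mathbb S^n\times(0,\infty)$, they are bounded between positive constants and uniformly Lipschitz in the second variable. This includes the Gauss image problem and the $L_p$ dual Minkowski problem for all exponents, with two measurable densities.

\begin{Theorem}\label{thm:bodies}
Let $K_1\subset K_2$ both satisfy \eqref{eq:gauss}, and let $\partial K_2$ be strictly convex over $\omega$. Then either $\rho_{K_1}<\rho_{K_2}$ in $\omega$, or $\rho_{K_1}\equiv\rho_{K_2}$ in $\omega$.
\end{Theorem}

When $G$ is Lipschitz in $\xi$ and both boundaries are $C^1$ and strictly convex, this is due to Jian and Tu \cite[Theorem 4.1]{JT}.

Finally, the proof applies to linear equations.

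\begin{Theorem}\label{thm:linear}
Let $v\in C^2(\Omega)$ with $D^2v>0$, assume that $\det D^2v\,dx$ is doubling, and let $S_t\Subset\Omega$ be a section of $v$. Let $\mathbf A$ be a measurable symmetric matrix field with $\lambda\cof D^2v\le\mathbf A\le\Lambda\cof D^2v$. Then every weak solution $h\ge0$ of $\dv(\mathbf A\nabla h)=0$ in $S_t$ satisfies
\[\sup_{S_{t/2}}h\le C\inf_{S_{t/2}}h,\]
where $C$ depends only on $n,\lambda,\Lambda$ and the doubling constant.
\end{Theorem}

The theorem of Caffarelli and Guti\'errez concerns $\mathbf A=\cof D^2v$. For measurable $\mathbf A$, Rakshit and Wu \cite{RW} recently proved a Harnack inequality whose constant depends on the mean curvature of the gradient graph of $v$ and on its derivative, hence on two derivatives of $\det D^2v$.

Let us describe the idea when $\phi=x\cdot y-z$. For each slope $y$, we compare the values of $u-v$ at the two points $\nabla u^*(y)$ and $\nabla v^*(y)$. That these values are ordered is the observation behind Aleksandrov's uniqueness argument; see \cite{Mc}. We use the gap between them as an energy density. It is nonnegative, so a Caccioppoli inequality for it needs only the bounds on $g$. This energy controls the $L^1$ norm of $\nabla H$ on a set, up to the mass which $\Delta v^*$ gives to that set. Since $\Delta v^*$ is the divergence of a H\"older vector field, this mass is bounded by a power larger than one of the perimeter. The gain drives a De Giorgi iteration in $W^{1,1}$.

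Estimating the Euclidean gradient by a degenerate energy and the trace of the inverse coefficient matrix is an old device \cite{T1,Lo}. Cui, Gu, Le, Wang and Zhou \cite{CGLWZ} recently combined it with the $C^{1,\alpha}$ estimate of the potential to bound the gradient of the Green function for $\mathbf A=\cof D^2v$. Their argument rests on the Caffarelli--Guti\'errez theory, which we do not use.

Section \ref{sec:pre} collects known facts on sections. Section \ref{sec:dg} contains the iteration in an abstract form, and Section \ref{sec:main} applies it to prove Theorems \ref{thm:main} and \ref{thm:linear}. Theorems \ref{thm:harnack} and \ref{thm:smp} are proved in Section \ref{sec:convex}, Theorem \ref{thm:bodies} in Section \ref{sec:mink}, and Theorem \ref{thm:entire} in Section \ref{sec:entire}. Two examples are given in Appendix \ref{sec:ex}.

\section{Preliminaries}\label{sec:pre}

The letters $c,C,N$ denote positive constants which may change from line to line. They depend only on the data of the statement being proved, and we call such constants universal.

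For a convex function $v$ on $\Omega$, we write $\M v(E)=|\partial v(E)|$. Given $p\in\partial v(x_0)$, the section of height $t$ is
\[S_t^v(x_0)=\{x\in\Omega:\ v(x)<v(x_0)+p\cdot(x-x_0)+t\}.\]
It is \emph{internal} if it is compactly contained in $\Omega$. For a bounded convex set $E$, we denote by $\frac12E$ its dilation by the factor $\frac12$ about its center of mass.

\begin{Definition}\label{def:doubling}
A Radon measure $\mu$ on $\Omega$ is doubling, with doubling constant $C_\mu$, if $\mu(E)\le C_\mu\,\mu(\frac12E)$ for all open convex sets $E\Subset\Omega$.
\end{Definition}

Densities comparable to $\sum_i|P_i|^{\alpha_i}$, with polynomials $P_i$ and $\alpha_i\ge0$, are doubling. If $v$ solves \eqref{eq:gmu} or \eqref{eq:FG}, then $\M v$ is comparable to $\mu$, so it is doubling as well.

\begin{Lemma}[Aleksandrov; see \cite{G}]\label{lem:alex}
Let $v$ be convex in $\Omega$. An internal section $S$ of height $t$ satisfies $t^n\le C_n|S|\,\M v(S)$. If $E\subset\Omega$ is bounded, open and convex, and $v$ differs from an affine function by at most $t$ on $E$, then $|E|\,\M v(\frac12E)\le C_nt^n$.
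\end{Lemma}

An internal section $S$ is \emph{normalized} if $B_1\subset S\subset B_n$, $\min_Sv=0$ and $v=1$ on $\partial S$. By John's lemma, any internal section can be normalized by subtracting the supporting function, dividing by the height, and making an affine change of variables. When two functions $u$ and $v$ are compared, we apply the same operations to both. They transform \eqref{eq:gmu} into an equation of the same form, with the same $\lambda,\Lambda$ and $C_\mu$.

\begin{Lemma}[Caffarelli \cite{C1,C2}; see also \cite{GH} and {\cite[Chapters 3 and 5]{G}}]\label{lem:caf}
Let $\M v$ be doubling and let $S$ be a normalized section. Then $v\in C^1(S)$. For each $\tau\in(0,1)$ there are $C$, $\alpha_0>0$ and $q>2$, depending only on $n,\tau$ and the doubling constant, such that
\[\dist(\{v\le\tau\},\partial S)\ge1/C,\qquad \|v\|_{C^{1,\alpha_0}(\{v\le\tau\})}\le C,\]
and
\begin{equation}\label{eq:modulus}
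v(x')\ge v(x)+\nabla v(x)\cdot(x'-x)+|x-x'|^q/C\qquad\text{for }x\in\{v\le\tau\},\ x'\in S .
\end{equation}
\end{Lemma}

We will approximate H\"older functions in the usual way. If $[\varphi]_{C^\alpha}\le1$ on some set and $\tau>0$, then $\varphi_\tau(y)=\inf_{y'}\{\varphi(y')+\tau^{\alpha-1}|y-y'|\}$ satisfies
\begin{equation}\label{eq:approx}
|\varphi-\varphi_\tau|\le\tau^\alpha,\qquad \operatorname{Lip}\varphi_\tau\le\tau^{\alpha-1}.
\end{equation}
We also recall the following elementary fact.

\begin{Lemma}\label{lem:iter}
Let $\gamma,N>0$ and $B\ge1$. If $0\le M_{i+1}\le B2^{Ni}M_i^{1+\gamma/2}$ for $i\ge0$ and $M_0\le c(N,\gamma)B^{-2/\gamma}$, then $M_i\to0$.
\end{Lemma}

\section{The De Giorgi Iteration}\label{sec:dg}

In this section $Y$ is a bounded Lipschitz domain, $0<\alpha<1$ and $\gamma=\alpha/(n-1)$. For a measurable set $A\subset Y$, define
\[\Gamma(A)=\sup\Big\{\int_A\dv\xi\,dy:\ \xi\in C^1(\overline Y;\R^n),\ \dv\xi\ge0,\ [\xi]_{C^\alpha(\overline Y)}\le1\Big\}.\]
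The choice $\xi=cy$ shows that $|A|\le C\Gamma(A)$. The next lemma is a trace inequality in the spirit of Maz'ya \cite{Ma}.

\begin{Lemma}\label{lem:trace}
Let $W\in W^{1,1}(Y)$, with $0\le W\le1$ and $W=1$ a.e.\ on $A$. Then, with $\|W\|=\|W\|_{W^{1,1}(Y)}$,
\[\Gamma(A)\le C\min\big\{\|W\|^{1-\alpha}|\{W>0\}|^\alpha,\ \|W\|^{1+\gamma}\big\}.\]
\end{Lemma}

\begin{proof}
We may assume $W\neq0$. Let $\xi$ be admissible, and let $\xi_\tau$ be obtained by applying \eqref{eq:approx} to each component. By the Gauss--Green formula and the trace theorem in $W^{1,1}(Y)$,
\begin{align*}
\int_A\dv\xi\le\int_YW^2\dv\xi
&=\int_YW^2\dv\xi_\tau-\int_Y\nabla(W^2)\cdot(\xi-\xi_\tau)+\int_{\partial Y}W^2(\xi-\xi_\tau)\cdot\nu\\
&\le C\tau^{\alpha-1}\int_YW^2+C\tau^\alpha\|W\| .
\end{align*}
Taking $\tau=\int W^2/\|W\|$, we get $\Gamma(A)\le C\|W\|^{1-\alpha}(\int W^2)^\alpha$. Now $\int W^2\le|\{W>0\}|$, and Sobolev's inequality gives $\int W^2\le\int W^{n/(n-1)}\le C\|W\|^{n/(n-1)}$.
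\end{proof}

We now fix a H\"older continuous function $d$ on $Y$, and put $Z_\rho=\{d<\rho\}$. We also fix a bounded continuous function $\ell$ on $Y$ and a finite measure $m$ on $Y$ with $dm\ge dy$. In the applications, $\ell$ is essentially $\log H$ and $dm$ is essentially $(1+|\nabla\ell|)\,dy$. Consider the following conditions, in which $0<r\le1$ and $t\in\R$ are arbitrary.

\smallskip\noindent
(A1) There is $\ell_r\in W^{1,1}(Y)$ with $|\ell-\ell_r|\le r$ and $|\nabla\ell_r|\,dy\le Cr^{-N}dm$.

\smallskip\noindent
(A2) If $1\le\rho<\rho+r\le4$, then the set $A=Z_\rho\cap\{t-1\le\ell<t\}$ satisfies
\[m(A)^2\le Cr^{-N}\,\Gamma(A)\int_{Z_{\rho+r}\cap\{\ell<t\}}e^{\ell-t}\,dm .\]

\noindent
(A3) If $1\le\rho<\rho+r\le\frac32$ and $\ell\le t+2$ on $Z_{\rho+r}$, then the set $A=Z_\rho\cap\{\ell\ge t+r\}$ satisfies
\[m(A)^2\le Cr^{-N}\,\Gamma(A)\,m(Z_{\rho+r}\cap\{\ell\ge t\}).\]

In the rest of this section, constants depend on $Y$, $\alpha$, the H\"older exponent and seminorm of $d$, and the constants in the hypotheses. They do not depend on $\sup|\ell|$ or on $m(Y)$. We write
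\[\Theta(E)=\min\{m(E)^{1-\alpha}|E|^\alpha,\ m(E)^{1+\gamma}\}.\]

\begin{Lemma}\label{lem:level}
Assume {\rm(A1)}. For an interval $I\subset\R$, let
\[E=Z_\rho\cap\{\ell\in I\},\qquad E'=Z_{\rho+r}\cap\{\dist(\ell,I)<r\}.\]
Then $\Gamma(E)\le Cr^{-N}\Theta(E')$.
\end{Lemma}

\begin{proof}
Since $d$ is H\"older, $\dist(Z_\rho,Y\setminus Z_{\rho+r})\ge cr^N$. Hence there is a Lipschitz function $\zeta$ with $1_{Z_\rho}\le\zeta\le1_{Z_{\rho+r}}$ and $|\nabla\zeta|\le Cr^{-N}$. Let $\chi:\R\to[0,1]$ be $4/r$-Lipschitz, equal to $1$ on the $r/4$-neighborhood of $I$, and equal to $0$ outside the $r/2$-neighborhood. Then $W=\zeta\,\chi(\ell_{r/4})$ satisfies $1_E\le W\le1_{E'}$, and $\|W\|\le Cr^{-N}m(E')$ by (A1). Apply Lemma \ref{lem:trace}.
\end{proof}

\begin{Proposition}\label{prop:weak}
Assume {\rm(A1)} and {\rm(A2)}, and let $Z_3$ be connected. Then there is $t_0\in\R$ such that
\[\ell\ge t_0\ \text{ on }Z_2,\qquad m(Z_2\cap\{\ell\ge t_0+s\})\le Ce^{-cs}\ \text{ for all }s\ge0 .\]
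\end{Proposition}

\begin{proof}
Let $I$ be $\R$, $(-\infty,t)$ or $[t,\infty)$, and accordingly let $\omega_I$ be $1$, $1_{\{\ell<t\}}$ or $\min\{1,e^{\ell-t}\}$. Let $E$ and $E'$ be as in Lemma \ref{lem:level}. We claim that
\begin{equation}\label{eq:key}
m(E)^2\le Cr^{-N}\,\Theta(E')\int_{Z_{\rho+r}}\omega_I\,dm\qquad\text{for }1\le\rho<\rho+r\le4 .
\end{equation}
Divide $I$ into intervals $[\tau_j-1,\tau_j)$, and let $E_j$, $E_j'$ be the corresponding sets. By (A2), Lemma \ref{lem:level} and the Cauchy--Schwarz inequality,
\[m(E)^2\le Cr^{-N}\Big(\sum_j\Theta(E'_j)\Big)\int_{Z_{\rho+r}}\sum_j1_{\{\ell<\tau_j\}}e^{\ell-\tau_j}\,dm .\]
The last sum is at most $C\omega_I$. The sets $E_j'$ lie in $E'$, and each point belongs to at most three of them. So $\sum_jm(E_j')^{1+\gamma}\le Cm(E')^{1+\gamma}$, and $\sum_jm(E'_j)^{1-\alpha}|E'_j|^\alpha\le3m(E')^{1-\alpha}|E'|^\alpha$ by H\"older's inequality. This proves \eqref{eq:key}.

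\smallskip
\emph{Step 1: the total mass.} For $I=\R$, \eqref{eq:key} gives $m(Z_\rho)\le Cr^{-N}m(Z_{\rho+r})^{1-\alpha/2}$. We iterate along the radii $4-2^{-i-1}$, $i\ge0$. Since $m(Y)<\infty$, we obtain
\begin{equation}\label{eq:mass}
m(Z_{7/2})\le\prod_{i\ge0}\big(C2^{Ni}\big)^{(1-\alpha/2)^i}\le C .
\end{equation}

\emph{Step 2: both tails are small.} Cover $Y$ by a fixed finite family of Lipschitz subdomains, so small that those which meet $Z_3$ lie in $Z_{7/2}$. On each of the latter, $\int|\nabla\ell_1|\le C$ by (A1) and \eqref{eq:mass}. As $Z_3$ is connected, any two of them are joined by a chain of such subdomains in which consecutive members intersect. By Poincar\'e's inequality there is $\bar t$ with $\int_{Z_3}|\ell-\bar t|\,dy\le C$. Thus $|Z_3\cap\{|\ell-\bar t|>s/2\}|\le C/s$. Using \eqref{eq:key} with $\rho=\frac52$ and $r=\frac12$, together with \eqref{eq:mass}, we find
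\begin{equation}\label{eq:tails}
m(Z_{5/2}\cap\{\ell<\bar t-s\})+m(Z_{5/2}\cap\{\ell\ge\bar t+s\})\le Cs^{-\alpha/2}\qquad\text{for }s\ge1 .
\end{equation}

\emph{Step 3: the lower bound.} Put $\rho_i=2+2^{-i-1}$ and
\[M_i=m\big(Z_{\rho_i}\cap\{\ell<\bar t-s-\tfrac12+2^{-i-1}\}\big).\]
By \eqref{eq:key} with $r=2^{-i-2}$, we have $M_{i+1}\le C2^{Ni}M_i^{1+\gamma/2}$. If $s$ is a large universal constant, then \eqref{eq:tails} and Lemma \ref{lem:iter} give $M_i\to0$. With $t_0=\bar t-s-\frac12$, the open set $Z_2\cap\{\ell<t_0\}$ has measure zero, so it is empty.

\smallskip
\emph{Step 4: exponential decay.} Let $P(t,\rho)=m(Z_\rho\cap\{\ell\ge t\})$. For $s\ge1$ and $\rho+r\le3$, we apply \eqref{eq:key} with $I=[t+s,\infty)$ and use \eqref{eq:mass}. This gives
\[P(t+s,\rho)\le Cr^{-N}\big(P(t,\rho+r)+e^{-s}\big)^{1+\gamma/2}.\]
Let $\epsilon_{i+1}=\epsilon_i^{1+\gamma/4}$, where $\epsilon_0\le1/e$ is a small universal constant. By \eqref{eq:tails} there is $s_0\le t_0+C$ with $P(s_0,\rho_0)\le\epsilon_0$. Put $s_{i+1}=s_i+\log(1/\epsilon_i)$. If $P(s_i,\rho_i)\le\epsilon_i$, then
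\[P(s_{i+1},\rho_{i+1})\le C2^{Ni}\epsilon_i^{\gamma/4}\,\epsilon_{i+1}\le\epsilon_{i+1},\]
where the last inequality holds for all $i$ once $\epsilon_0$ is small enough. Hence $P(s_i,2)\le\epsilon_i$ for all $i$. Summing a geometric series gives $s_{i+1}-s_0\le C\log(1/\epsilon_i)$. For $s_i\le t<s_{i+1}$ we therefore have $P(t,2)\le\epsilon_i\le e^{-c(t-s_0)}$. For $t<s_0$ we use \eqref{eq:mass}.
\end{proof}

\begin{Proposition}\label{prop:sup}
Assume {\rm(A1)} and {\rm(A3)}, and suppose that $m(Z_{3/2}\cap\{\ell\ge t_0+s\})\le C_0e^{-c_0s}$ for all $s\ge0$. Then $\ell\le t_0+C$ on $Z_1$.
\end{Proposition}

\begin{proof}
Let $P$ be as in Step 4 above. We first show that there are $c_1$ and $N_1$ such that, for $1\le\rho<\rho+\sigma\le\frac32$,
\begin{equation}\label{eq:drop}
\ell\le t+2\text{ on }Z_{\rho+\sigma}\quad\text{and}\quad P(t,\rho+\sigma)\le c_1\sigma^{N_1}\qquad\Longrightarrow\qquad\ell\le t+1\text{ on }Z_\rho .
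\end{equation}
Put $M_i=P(t+\sigma-2^{-i}\sigma,\ \rho+2^{-i}\sigma)$. By (A3) and Lemma \ref{lem:level} with $r=2^{-i-1}\sigma$, we have $M_{i+1}\le C\sigma^{-N}2^{Ni}M_i^{1+\gamma/2}$. Lemma \ref{lem:iter} gives $M_i\to0$, so $\ell\le t+\sigma$ on $Z_\rho$. This proves \eqref{eq:drop}.

Define $\sigma_j$ by $c_1\sigma_j^{N_1}=C_0e^{-c_0(s+j)}$, where $s$ is a constant so large that $\sum_{j\ge0}\sigma_j\le\frac12$. Let $\rho_0=1$ and $\rho_{j+1}=\rho_j+\sigma_j$. Consider the assertion that $\ell\le t_0+s+j+1$ on $Z_{\rho_j}$. It holds for large $j$, because $\ell$ is bounded. By \eqref{eq:drop} with $t=t_0+s+j$, the assertion for $j+1$ implies the one for $j$. So it holds for $j=0$.
\end{proof}

\section{The Harnack Inequality for Equations of the Monge-Amp\`ere Type}\label{sec:main}

We work under the hypotheses of Theorem \ref{thm:main}. We may assume $\varepsilon>0$, since the case $\varepsilon=0$ follows by letting $\varepsilon\to0$. Write $h=u-v$ and $a=a(y)=T_v(y)$. By continuity, $a(y)$ is a maximizer in the definition of $v^\phi(y)$ for every $y\in Y'$. In pointwise statements, $b=b(y)$ denotes any maximizer in the definition of $u^\phi(y)$; thus $b=T_u$ almost everywhere.

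By \eqref{eq:phi1},
\begin{equation}\label{eq:z}
|z-z'|\le L|\phi(x,y,z)-\phi(x',y',z')|+L^2\big(|x-x'|+|y-y'|\big).
\end{equation}
Since $\phi(a,y,v(a))=v^\phi(y)$, it follows that $v\circ a$ is $\alpha$-H\"older. As $\nabla v^\phi=D_y\phi(a,y,v(a))$ almost everywhere, we have $v^\phi\in C^1(Y')$ and $[\nabla v^\phi]_{C^\alpha(Y')}\le C$.

We have $\phi(a,y,u(a))\le u^\phi(y)\le\phi(a,y,v(a))$. So there is a unique $U=U(y)$ with
\begin{equation}\label{eq:U}
0\le U\le h(a),\qquad \phi(a,y,v(a)+U)=u^\phi(y).
\end{equation}
By \eqref{eq:z}, $U$ is $\alpha$-H\"older. Consequently
\begin{equation}\label{eq:theta}
U=\vartheta H,\qquad\text{where}\quad \frac1\vartheta=\int_0^1|\phi_z(a,y,v(a)+\tau U)|\,d\tau,\quad \frac1L\le\vartheta\le L,\quad[\log\vartheta]_{C^\alpha}\le C .
\end{equation}
Finally, put
\[\D=v^\phi(y)-\phi(b,y,v(b))\ge0,\qquad w=|a-b|+U+\varepsilon .\]
The quantity $\D$ will serve as the energy density. In optimal transportation, where $\phi_z=-1$, one has simply $U=H=h(b)+\D$, and the next lemma is immediate.

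\begin{Lemma}\label{lem:point}
On $Y$ we have $\D\le H$, $h(b)\le LH$ and
\begin{equation}\label{eq:gap}
U-h(b)\ge\D/L-CUw .
\end{equation}
Moreover, $|\nabla H|\le Cw$ almost everywhere.
\end{Lemma}

\begin{proof}
Fix $y$, and let $\Psi_x(\tau)=\phi(x,y,v(x))-\phi(x,y,v(x)+\tau)$. Then $\Psi_x(0)=0$ and $1/L\le\Psi'_x\le L$. Also $\Psi_a(U)=H$ and $\Psi_b(h(b))=H-\D$. This gives the first two inequalities. By \eqref{eq:z},
\[|v(a)-v(b)|+|v(a)-u(b)|\le C(H+|a-b|)\le Cw .\]
Hence $|\nabla H|=|D_y\phi(a,y,v(a))-D_y\phi(b,y,u(b))|\le Cw$ almost everywhere.

Let $\tau_*=\min\{U,h(b)\}$. Since $\phi_z$ is Lipschitz, $|\Psi_a(\tau_*)-\Psi_b(\tau_*)|\le CUw$. Therefore
\[\D=\Psi_a(U)-\Psi_b(h(b))\le\big[\Psi_a(U)-\Psi_a(\tau_*)\big]-\big[\Psi_b(h(b))-\Psi_b(\tau_*)\big]+CUw .\]
One of the brackets vanishes, and their difference equals $U-h(b)$ times a number in $[1/L,L]$. This proves \eqref{eq:gap}.
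\end{proof}

The following lemma replaces ellipticity. We put $\beta=\alpha/(1+\alpha)$.

\begin{Lemma}\label{lem:cs}
There is a universal constant $C_1$ such that
\begin{equation}\label{eq:close}
|a-b|\le C_1H^\beta\qquad\text{on }Y .
\end{equation}
For every measurable set $A\subset Y$,
\begin{equation}\label{eq:cs}
\Big(\int_A|a-b|\,dy\Big)^2\le C\,\Gamma(A)\int_A\D\,dy .
\end{equation}
\end{Lemma}

\begin{proof}
Let $s_0=\min\{1,\frac12\dist(Y,\partial Y')\}$ and $0<s\le s_0$. Put $V(y)=v^\phi(y)+L|y|^2$. By \eqref{eq:phi1}, $V$ is a maximum of functions which are convex on each ball in $Y'$, so it is convex on such balls. Define a vector field $\xi^s\in C^1(\overline Y)$ by
\[\xi^s_i(y)=\frac{V(y+se_i)-V(y-se_i)}s=\int_{-1}^1\partial_iV(y+\tau se_i)\,d\tau .\]
Then $[\xi^s]_{C^\alpha(\overline Y)}\le C$ and $0\le\partial_i\xi_i^s\le Cs^{\alpha-1}$ for each $i$.

Fix $y\in Y$ and $b=b(y)$. The function $\Phi(y')=\phi(b,y',v(b))+L|y'|^2$ is convex on $B_{2s_0}(y)$, lies below $V$, and satisfies $\Phi(y)=V(y)-\D$. For $e=\pm e_i$ we get
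\[V(y)-\D+s\nabla\Phi(y)\cdot e\le V(y+se)\le V(y)+s\nabla V(y+se)\cdot e .\]
By the convexity of $V$, we have $(\nabla V(y+se)-\nabla V(y))\cdot e\le s\,\partial_i\xi^s_i(y)$. Therefore
\[|\partial_i\Phi(y)-\partial_iV(y)|\le\D/s+s\,\partial_i\xi^s_i(y).\]
Now $\nabla\Phi(y)-\nabla V(y)=D_y\phi(b,y,v(b))-D_y\phi(a,y,v(a))$. Summing over $i$ and using \eqref{eq:phi2}, we obtain
\[|a-b|\le C\D/s+Cs\dv\xi^s .\]
It follows that
\[|a-b|\le\frac{CH}s+Cs^\alpha,\qquad \int_A|a-b|\le\frac Cs\int_A\D+Cs\,\Gamma(A).\]
Both inequalities also hold for $s>s_0$, because $|a-b|\le L$ and $|A|\le C\Gamma(A)$. Minimizing over $s>0$ gives \eqref{eq:close} and \eqref{eq:cs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Section \ref{sec:dg} with
\[\ell=\log(U+\varepsilon),\qquad dm=e^{-\ell}w\,dy=\big(1+e^{-\ell}|a-b|\big)dy,\qquad d=|a-x_0|/R .\]
All balls in this proof are centered at $x_0$.

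\smallskip
\emph{Condition {\rm(A1)}.} By \eqref{eq:approx} and \eqref{eq:theta}, there is $\vartheta_r$ with $|\log\vartheta_r-\log\vartheta|\le r$ and $\operatorname{Lip}\log\vartheta_r\le Cr^{-1/\alpha}$. Let $\ell_r=\log(\vartheta_rH+\varepsilon)$. Then $|\ell_r-\ell|\le r$ and $|\nabla\ell_r|\le Cr^{-1/\alpha}+Ce^{-\ell}|\nabla H|$. Since $|\nabla H|\le Cw$, (A1) holds.

\smallskip
\emph{Condition {\rm(A2)}.} Let $k=e^t$ and $Q=Z_{\rho+r}\cap\{\ell<t\}$. Choose $\eta$ with $1_{B_{\rho R}}\le\eta\le1_{B_{(\rho+r)R}}$ and $\operatorname{Lip}\eta\le C/r$, and put
\[\psi=\eta\,(k-\varepsilon-h)_+\qquad\text{on }X.\]
Then $0\le\psi\le k$. Since $h(a)\ge U$, we have $\psi(a)=0$ outside $Q$. The hypothesis of (i) gives $\int_Y\psi(b)g_1\le\int_Y\psi(a)g_2$. As $|g_1-g_2|\le Cw$,
\begin{equation}\label{eq:test1}
\int_Q\big(\psi(b)-\psi(a)\big)g_1\,dy\le Ck\int_Qw\,dy .
\end{equation}
On $Q$ we have
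\[\psi(a)\le\eta(a)(k-\varepsilon-U),\qquad\psi(b)\ge\eta(a)(k-\varepsilon-h(b))-Ck|a-b|/r .\]
Since $U\le k$ on $Q$, \eqref{eq:gap} yields $\psi(b)-\psi(a)\ge\eta(a)\D/L-Ckw/r$ there. Inserting this in \eqref{eq:test1}, we get the Caccioppoli inequality
\begin{equation}\label{eq:cacc}
\int_{Z_\rho\cap\{\ell<t\}}\D\,dy\le\frac{Ck}r\int_Qw\,dy=\frac{Ck^2}r\int_Qe^{\ell-t}\,dm .
\end{equation}
Let $A$ be the set in (A2). Then $m(A)\le|A|+ek^{-1}\int_A|a-b|$, and $|A|^2\le C\Gamma(A)\int_Qe^{\ell-t}dm$. So (A2) follows from \eqref{eq:cs} and \eqref{eq:cacc}.

Let $t_0$ be given by Proposition \ref{prop:weak}. For a small $p>0$,
\[\int_{Z_2}e^{p\ell}\,dy\le Ce^{pt_0}\le C\inf_{Z_2}e^{p\ell}.\]
Since $e^\ell$ is comparable to $H+\varepsilon$, this proves (i).

\smallskip
\emph{Condition {\rm(A3)}.} Now assume the hypotheses of (ii). Then $H\le L\delta_*$, and we fix $\delta_*$ so small that
\begin{equation}\label{eq:delta}
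C_1H^\beta\le R/2 .
\end{equation}
We use the sublevel sets $Z'_\rho$ of the H\"older function $d'=(|a-x_0|-C_1H^\beta)/R$. They satisfy $Z_\rho\subset Z'_\rho\subset Z_{\rho+1/2}$. By \eqref{eq:close},
\begin{equation}\label{eq:binball}
b(y)\in B_{\rho R}\quad\Longrightarrow\quad y\in Z'_\rho .
\end{equation}
We verify (A3) for these sets. Suppose that $\ell\le t+2$ on $Z'_{\rho+r}$, and put
\[k=e^t,\qquad A=Z'_\rho\cap\{\ell\ge t+r\},\qquad Q=Z'_{\rho+r}\cap\{\ell\ge t\}.\]
Let $c_0\in(0,1)$ be a small constant. If $k^\beta\ge c_0r$, then $m(A)\le(1+L/k)|A|\le Cr^{-1/\beta}\Gamma(A)$. Since also $m(A)\le m(Q)$, (A3) holds in this case.

Suppose that $k^\beta<c_0r$. On $Z'_{\rho+r}$ we have $U+\varepsilon\le e^2k$, so $H\le Ck$, and $w\le Ck^\beta\le Cc_0r$ by \eqref{eq:close}. In view of \eqref{eq:gap}, we can fix $c_0$ so that
\begin{equation}\label{eq:small}
C_1H^\beta\le rR/2\quad\text{and}\quad U\ge h(b)-rk/2\qquad\text{on }Z'_{\rho+r}.
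\end{equation}
Choose $\eta$ with $1_{B_{(\rho+r/2)R}}\le\eta\le1_{B_{(\rho+r)R}}$ and $\operatorname{Lip}\eta\le C/r$. Put
\[\chi(\tau)=\big(\tau+\varepsilon-(1+r/2)k\big)_+,\qquad\psi=\eta\,\chi(h).\]
By \eqref{eq:small}, $\eta(a)=1$ on $A$. By \eqref{eq:binball} and \eqref{eq:small}, $\psi(b)=0$ outside $Q$. On $Q$ we have $\chi(h(b))\le LH+\varepsilon\le Ck$. The equation $\int_Y\psi(a)g_2=\int_Y\psi(b)g_1$ therefore gives
\begin{equation}\label{eq:test2}
\int_Q\big(\psi(a)-\psi(b)\big)g_2\,dy\le Ck\int_Qw\,dy .
\end{equation}
The function $\chi$ is nondecreasing and $1$-Lipschitz. So \eqref{eq:U} and \eqref{eq:gap} show that, on $Q$,
\[\psi(a)-\psi(b)\ge\eta(a)\big[\chi(U)-\chi(U-\D/L)\big]-Ckw/r .\]
The bracket is nonnegative. On $A$ we have $U+\varepsilon\ge(1+r)k$ and $\D\le H\le Ck$, so there the bracket is at least $\min\{\D/L,rk/2\}\ge cr\D$. Hence \eqref{eq:test2} gives
\[\int_A\D\,dy\le\frac{Ck}{r^2}\int_Qw\,dy\le\frac{Ck^2}{r^2}\,m(Q).\]
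Since $m(A)\le|A|+k^{-1}\int_A|a-b|$ and $|A|^2\le C\Gamma(A)m(Q)$, (A3) follows from \eqref{eq:cs}.

As $Z'_{3/2}\subset Z_2$, Propositions \ref{prop:weak} and \ref{prop:sup} give $t_0\le\ell\le t_0+C$ on $Z_1\subset Z_1'$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
The hypotheses are invariant under normalization, so we assume that $t=1$ and $S_1$ is normalized. The equation is locally uniformly elliptic, though not with universal constants, so $h$ is continuous. Fix $x_1\in S_{1/2}$. By Lemma \ref{lem:caf}, there are universal $r_0,R>0$ with $B_{4R}(x_1)\subset S_{3/4}$ and
\[\nabla v(B_{4R}(x_1))\Subset Y:=B_{r_0}(\nabla v(x_1))\Subset\nabla v(S_{3/4}).\]
The map $a=(\nabla v)^{-1}$ belongs to $C^1(\overline Y)$, and $[a]_{C^\alpha(\overline Y)}\le C$ with $\alpha=1/(q-1)$, by \eqref{eq:modulus}. We identify $x$ with $y=\nabla v(x)$, and write $\mathbf V=\cof D^2v$. Then
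\[\dv a\,dy=\tr\mathbf V\,dx,\qquad|\nabla_y(h\circ a)|\,dy=|\mathbf V\nabla h|\,dx .\]
For $\varepsilon>0$, put
\[\ell=\log(h+\varepsilon),\qquad dm=dy+e^{-\ell}\big(|\mathbf V\nabla h|+|\mathbf A\nabla h|\big)dx,\qquad d=|a-x_1|/R .\]
Condition (A1) holds with $\ell_r=\ell$. We have $(|\mathbf V\nabla h|+|\mathbf A\nabla h|)^2\le C(\tr\mathbf V)\,\mathbf A\nabla h\cdot\nabla h$, and $a/C$ is admissible in the definition of $\Gamma$. In place of \eqref{eq:cs}, we thus have
\[\Big(\int_A\big(|\mathbf V\nabla h|+|\mathbf A\nabla h|\big)dx\Big)^2\le C\,\Gamma(A)\int_A\mathbf A\nabla h\cdot\nabla h\,dx .\]
Let $A$ be the set in (A2) or (A3), and let $k$ and $Q$ be as in the preceding proof, with $Z'_\rho=Z_\rho$. Let $\eta$ be a cutoff between $B_{\rho R}(x_1)$ and $B_{(\rho+r)R}(x_1)$. Test the equation with $\eta(k-\varepsilon-h)_+$ in the first case, and with $\eta(h+\varepsilon-k)_+$ in the second. In both cases,
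\[\int_A\mathbf A\nabla h\cdot\nabla h\,dx\le\frac{Ck}r\int_Q|\mathbf A\nabla h|\,dx\le\frac{Ck}r\int_Qe^\ell\,dm .\]
So (A2) and (A3) follow as before. Propositions \ref{prop:weak} and \ref{prop:sup} give $\osc_{B_R(x_1)}\log(h+\varepsilon)\le C$. We conclude by a chain of balls in the convex set $S_{1/2}$, letting $\varepsilon\to0$.
\end{proof}

\section{The Harnack Inequality and the Strong Maximum Principle for Convex Solutions}\label{sec:convex}

In this section $\phi=x\cdot y-z$ and $J=\R$. With the notation of Section \ref{sec:main}, we then have
\begin{equation}\label{eq:order}
h(b)\le H\le h(a).
\end{equation}

\begin{Lemma}\label{lem:setup}
Let $v$ be convex and $C^1$ near $X=\overline{B_{4R}(x_1)}$. Suppose that $|\nabla v|\le M-1$ on $X$, and that the inequality in \eqref{eq:modulus} holds for $x,x'\in X$. Take $Y=B_M$, $Y'=B_{M+1}$ and $x_0=x_1$. Then $T_v$ is H\"older with exponent $1/(q-1)$, and $Z_\rho=\nabla v(B_{\rho R}(x_1))$ is connected for $\rho\le4$. For every convex function $u$ and every Borel set $E\subset B_{4R}(x_1)$,
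\[\M_gu(E)=\int_{\partial u(E)\cap Y}g\,dy,\qquad\text{and}\qquad u^\phi=u^*\ \text{ on }\partial u(E)\cap Y.\]
\end{Lemma}

\begin{proof}
Let $a$ and $a'$ be maximizers for $v^\phi(y)$ and $v^\phi(y')$. Since $X$ is convex, $(\nabla v(a)-y)\cdot(a'-a)\ge0$ and $(\nabla v(a')-y')\cdot(a-a')\ge0$. With \eqref{eq:modulus}, this gives
\[(y-y')\cdot(a-a')\ge(\nabla v(a)-\nabla v(a'))\cdot(a-a')\ge c|a-a'|^q,\]
which proves the H\"older bound. The other statements hold because an interior point $x$ of $X$ is a maximizer for $u^\phi(y)$ exactly when $y\in\partial u(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harnack}]
(i) We assume that $t=1$ and that $S_1$ is normalized. It is enough to find universal $\delta_0,R_0>0$ and $C_0\ge1$ such that
\begin{equation}\label{eq:local}
x_1\in S_{1/2},\quad h(x_1)\le\delta_0\qquad\Longrightarrow\qquad h\le C_0h(x_1)\ \text{ in }B_{R_0}(x_1).
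\end{equation}
Indeed, any two points of $S_{1/2}$ are joined within $S_{1/2}$ by a universal number $N$ of steps shorter than $R_0$, and we can take $\delta=\frac12\delta_0C_0^{-N}$.

We first show that $h$ is uniformly small near $x_1$. By Lemma \ref{lem:caf}, there are universal $R$ and $M$ for which $\overline{B_{4R}(x_1)}\subset S_{3/4}$ and Lemma \ref{lem:setup} applies. In $B_{4R}(x_1)$ we have $\M_gu\le\mu=\M_gv$. By \eqref{eq:order}, $H(\nabla v(x_1))\le\delta_0$. So Theorem \ref{thm:main}(i) gives $\int_{Z_1}H^p\le C\delta_0^p$. The function $H$ is Lipschitz, and $Z_1$ contains a ball of universal radius about each point of $Z_{1/2}$. Hence $H\le C\delta_0^c$ on $Z_{1/2}$.

Let $\sigma>0$ be small. Apply \eqref{eq:close} and \eqref{eq:order} at $y=\nabla v(x)$, for $x\in B_{R/2}(x_1)$. If $\delta_0$ is small in terms of $\sigma$, we see that every such $x$ is within distance $\sigma$ of the set $\{h\le\sigma\}$. Let now $x\in B_{R/4}(x_1)$. For each unit vector $e$, that set contains a point within distance $\sigma$ of $x+2\sigma e$. So $x$ lies in the convex hull of $\{h\le\sigma\}\cap\overline{B_{3\sigma}(x)}$. Since $u$ is convex and $v$ is Lipschitz, we conclude that
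\[h\le C\sigma\qquad\text{in }B_{R/4}(x_1).\]

In particular, the subgradients of $u$ on $\overline{B_{R/8}(x_1)}$ are universally bounded. We use Lemma \ref{lem:setup} again, with $R'=R/32$ in place of $R$, and with a universal $M$ so large that $Y$ contains these subgradients. From now on $H$ and $Z_\rho$ refer to this choice. Then $\M_gu=\M_gv$ in $B_{4R'}(x_1)$. We fix $\sigma$, and then $\delta_0$, so that $C\sigma\le\delta_*$. By Theorem \ref{thm:main}(ii),
\[\sup_{Z_1}H\le CH(\nabla v(x_1))\le Ch(x_1).\]
Let $x\in B_{R'/2}(x_1)$ and $y\in\partial u(x)$. We may take $b(y)=x$. Then $y\in Z_1$, by \eqref{eq:close} and \eqref{eq:delta}. So $h(x)\le H(y)\le Ch(x_1)$, which proves \eqref{eq:local}.

(ii) Let $\omega(s)=\osc_{S_s}h$ for $s\le t$. If $\omega(s)\le\delta s$, we apply (i) in $S_s$ to the solutions $u-\inf_{S_s}h$ and $v$, and get
\begin{equation}\label{eq:osc1}
\omega(s/2)\le(1-1/C)\,\omega(s).
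\end{equation}
If $\omega(s)>\delta s$, we normalize $S_s$. The normalized functions $u$ and $v$ are convex, with oscillation at most $1+\omega(s)/s\le C\omega(s)/s$. So they are $C\omega(s)/s$-Lipschitz on $\{v\le\frac12\}$. By \eqref{eq:modulus}, the set $\{v<\tau\}$ has diameter at most $C\tau^{1/q}$. Therefore
\begin{equation}\label{eq:osc2}
\omega(\tau s)\le C\tau^{1/q}\omega(s)\qquad\text{for all }0<\tau\le1 .
\end{equation}
We use \eqref{eq:osc1} for $s=t,t/2,t/4,\dots$ as long as $\omega(s)\le\delta s$, and \eqref{eq:osc2} at the first height where this fails. This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smp}]
We first check that $v$ has an internal section at $x_0$. This is clear if $x_0$ is a strictly convex point of $v$. If it is a strictly convex point of $u$, we argue as in \cite[Lemma 3.3]{JT}. Take $p\in\partial v(x_0)\subset\partial u(x_0)$ and a ball $B\Subset\Omega$ about $x_0$. Let $S^u_t\subset S_t^v$ be the sections with slope $p$ of the restrictions of $u$ and $v$ to $B$. Then $\diam S^u_t\to0$ as $t\to0$. We have $\M u\le C\mu$ and $\mu\le C\M v$. For small $t$, Lemma \ref{lem:alex} and the doubling condition give
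\[|S^v_t|\,\mu(S_t^v)\le Ct^n\le C|S_t^u|\,\mu(S_t^u)\le C|S^u_t|\,\mu(S^v_t).\]
So the nested convex sets $S_t^u\subset S^v_t$ have comparable volumes. By John's lemma, $S^v_t$ lies in a bounded dilation of $S^u_t$. Thus $\diam S_t^v\to0$, as required.

Now let $x_0$ be any point where $u=v$ and $v$ has an internal section. By Lemma \ref{lem:caf}, we can apply Lemma \ref{lem:setup} in a small ball $B_{4R}(x_0)$. With $b=T_u(y)$, put
\begin{equation}\label{eq:g12}
g_1(y)=G(y,u^\phi(y))\,\frac{F(b,v(b))}{F(b,u(b))},\qquad g_2(y)=G(y,v^\phi(y)).
\end{equation}
These functions are bounded between positive constants, and $|g_1-g_2|\le C(H+h(b))\le CH$. In $B_{4R}(x_0)$,
\[\M_{g_1}u\le\frac{F(x,v)}{F(x,u)}\,F(x,u)\,\mu=\M_{g_2}v .\]
Since $H(\nabla v(x_0))\le h(x_0)=0$, Theorem \ref{thm:main}(i) with $\varepsilon=0$ shows that $H=0$ on $Z_1$. By \eqref{eq:close} and Lemma \ref{lem:point}, $a=b$ and $h(a)=0$ on $Z_1$. This means that $u=v$ in $B_R(x_0)$.

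Finally, let $\mu$ be the Lebesgue measure, so that $\det D^2v\ge\lambda/\Lambda$. The set $O$ of points at which $v$ has an internal section is open, by Lemma \ref{lem:caf}. By Mooney's theorem \cite[Theorem 1.1]{Mo}, at $\mathcal H^{n-1}$-almost every point some supporting hyperplane touches the graph of $v$ only at that point. Thus $\mathcal H^{n-1}(\Omega\setminus O)=0$, and $O$ is connected and dense. We have shown that $\{u=v\}\cap O$ is nonempty and open. It is also closed in $O$. Hence $u\equiv v$.
\end{proof}

\section{Applications to the Minkowski Problem}\label{sec:mink}

In the usual reduction of \eqref{eq:gauss} to an equation on a hyperplane, the normal vector depends on both $\nabla u$ and $u^*\circ\nabla u$. A measurable function of the normal is therefore not covered by \eqref{eq:FG}. We use instead the logarithmic cost, as in Oliker's treatment of Aleksandrov's problem \cite{O}.

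\begin{proof}[Proof of Theorem \ref{thm:bodies}]
It suffices to show that the set where $\rho_{K_1}=\rho_{K_2}$ is open in $\omega$. Let $\theta_0$ belong to it. Near $\rho_{K_2}(\theta_0)\theta_0$, the boundary of $K_2$ is the graph over $\theta_0^\perp$ of a strictly convex function. The radial projection of this graph to $\mathbb S^n$, and the map from slopes to unit normals, are locally bi-Lipschitz. So by \eqref{eq:gauss}, the Monge-Amp\`ere measure of this function is comparable to the Lebesgue measure. By Lemma \ref{lem:caf}, $\boldsymbol\alpha_{K_2}$ is a homeomorphism, with H\"older inverse, from a neighborhood of $\theta_0$ onto a neighborhood of a point $\xi_0$. Note that $\theta_0\cdot\xi_0>0$.

We work in smooth charts about $\theta_0$ and $\xi_0$. Let $X$ be a small closed ball about $\theta_0$, and let $Y\Subset Y'\subset\boldsymbol\alpha_{K_2}(X)$ be balls about $\xi_0$. Put
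\[\phi(\theta,\xi,z)=\log(\theta\cdot\xi)-z,\qquad u=-\log\rho_{K_1},\qquad v=-\log\rho_{K_2}.\]
The spherical gradient of $\phi$ in $\xi$ is $\theta/(\theta\cdot\xi)-\xi$, which is bi-Lipschitz in $\theta$. So \eqref{eq:phi1} and \eqref{eq:phi2} hold. We have $u\ge v$, and on $Y'$ we have $v^\phi=\log h_{K_2}$ and $T_v=\boldsymbol\alpha_{K_2}^{-1}$. Choose $R$ with $B_{4R}(\theta_0)\subset T_v(Y)$. Then $Z_3$ is homeomorphic to a ball.

Suppose that $\theta=T_u(\xi)\in B_{4R}(\theta_0)$. Then the linear function $x\mapsto x\cdot\xi$ has a local maximum on $K_1$ at $\rho_{K_1}(\theta)\theta$, and by convexity this maximum is global. Thus $\xi\in\boldsymbol\alpha_{K_1}(\theta)$ and $u^\phi(\xi)=\log h_{K_1}(\xi)$.

Define $g_1$ and $g_2$ by \eqref{eq:g12}, with $G(\xi,e^z)$ and $F(\theta,e^{-z})$ in place of $G$ and $F$, and multiply both by the volume element of the chart. Then $|g_1-g_2|\le CH$, and \eqref{eq:gauss} gives $\M_{g_1}u\le\M_{g_2}v$ in $B_{4R}(\theta_0)$. Since $H(\xi_0)=0$, Theorem \ref{thm:main}(i) gives $H=0$ on $Z_1$. By \eqref{eq:close} and Lemma \ref{lem:point}, $u=v$ in $B_R(\theta_0)$.
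\end{proof}

\section{The Set of Entire Solutions}\label{sec:entire}

Let $v\in\E$, so that $\lambda/\Lambda\le\det D^2v\le\Lambda/\lambda$. By \cite{C1}, the set where $v$ agrees with a supporting function is either a point or has no extreme points. In the second case it contains a line, which forces $\M v=0$. Hence all sections of $v$ are bounded. By Lemma \ref{lem:alex}, a section of height $t$ has volume at most $Ct^{n/2}$.

By the $C^{1,\alpha_0}$ estimate of Lemma \ref{lem:caf}, $\tau S_t^v(0)\subset S^v_{C\tau^{1+\alpha_0}t}(0)$ for small $\tau$. Choosing $C\tau^{1+\alpha_0}t=1$, we get $\diam S^v_t(0)=o(t)$ as $t\to\infty$. So $v$ grows superlinearly and attains its minimum.

The proof of (ii) below is a covering argument of the kind used for attractors of evolution equations. The result may be compared with the theorem of Colding and Minicozzi \cite{CM} on harmonic functions of polynomial growth.

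\begin{proof}[Proof of Theorem \ref{thm:entire}]
(i) We may assume $\inf(u-v)=0$. Let $t\to\infty$ in Theorem \ref{thm:harnack}(i).

(ii) The set $\E$ is the union, over the integers $M\ge1$, of the sets
\[\E_M=\{v\in\E:\ v\ge-M\text{ in }\R^n,\ v\le M\text{ in }B_1\}.\]
It suffices to bound the dimension of the restrictions of $\E_M$ to $\overline B_R$, independently of $M$ and $R$.

Let $v\in\E_M$ and $t\ge8M$. The set $\{v<t\}$ contains $B_1$, and is a section at the minimum point of $v$, of height at most $2t$. By the volume bound, it lies in $B_{Ct^{n/2}}$. After this section is normalized, the set $\{v\le t/2\}$ lies below the level $\frac23$. Applying Lemma \ref{lem:caf} to $\{v<2t\}$, we thus get
\begin{equation}\label{eq:dilate}
z+(1+c)\big(\{v<t\}-z\big)\subset\{v<2t\}\qquad\text{for all }z\in\{v<t\}.
\end{equation}
For $\sigma>0$, put
\[\mathcal B(v,t,\sigma)=\{u\in\E_M:\ |u-v|\le\sigma\text{ on }\{v<t\}\}.\]

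\emph{Claim 1. For $t\ge8M$, the set $\E_M$ is covered by $Ct^{N_0}$ sets of the form $\mathcal B(v,t,t/4)$, with $v\in\E_M$ and $N_0=N_0(n)$.}

For $u\in\E_M$, John's lemma gives an affine map $T$ with $T(B_1)\subset\{u<t\}\subset T(B_n)$. Its coefficients are bounded by $Ct^{n/2}$, and the inverse of its linear part has norm at most $n$. We round the coefficients to multiples of a small dimensional constant. The new map $T$ belongs to a fixed list of at most $Ct^{N_0}$ maps, and
\[T(B_{1/2})\subset\{u<t\}\subset T(B_{2n}).\]
By iterating \eqref{eq:dilate}, we get $T(B_{4n})\subset\{u<Ct\}$. So the convex function $u\circ T/t$ is universally bounded on $B_{4n}$, and universally Lipschitz on $B_{2n}$. Hence the functions $u$ with a given $T$ fall into at most $C$ classes, in each of which any two functions differ by at most $t/4$ on $T(B_{2n})$. We choose one $v$ in each class.

\smallskip
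\emph{Claim 2. There is a universal $N_1$ such that, for $t\ge32M$ and $\sigma\le t/4$, each set $\mathcal B(v,t,\sigma)$ is covered by $N_1$ sets of the form $\mathcal B(v',t/4,\sigma/16)$, with $v'\in\E_M$.}

Normalize the section $\{v<t\}$, and let $Q\subset B_n$ be the image of $\{v\le t/2\}$. By Lemma \ref{lem:caf}, at each $x\in Q$ the section of a universal height $c$ lies in the normalized section, and each $x'\in Q\setminus\{x\}$ lies in the section at $x$ of height $C|x-x'|$. So by Theorem \ref{thm:harnack}(ii), the functions $(u-v)/\sigma$, for $u\in\mathcal B(v,t,\sigma)$, have universally bounded $C^\kappa(Q)$ norms in the normalized coordinates. Therefore $\mathcal B(v,t,\sigma)$ splits into $N_1$ classes, in each of which any two functions differ by at most $\sigma/16$ on $\{v\le t/2\}$.

Choose $v'$ in a given class. Then $v'\ge t/4$ on $\{v=t/2\}$. The convex sets $\{v'<t/4\}$ and $\{v<t/2\}$ both contain $0$, so the first lies in the second. Thus the class is contained in $\mathcal B(v',t/4,\sigma/16)$.

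\smallskip
By \eqref{eq:dilate}, there is $t_*\ge8M$ such that $\overline B_R\subset\{v<t_*\}$ for all $v\in\E_M$. Apply Claim 1 with $t=4^jt_*$, and then Claim 2 successively $j$ times. This covers $\E_M$ by $C(4^jt_*)^{N_0}N_1^j$ sets of the form $\mathcal B(v,t_*,4^{-j-1}t_*)$. Each of them has diameter at most $4^{-j}t_*$ in $C(\overline B_R)$. Letting $j\to\infty$, we see that the dimension is at most $N_0+\log_4N_1$.
\end{proof}

\appendix
\section{Examples}\label{sec:ex}

\begin{Example}\label{ex:small}
Let $v=\frac12|x|^2$ and $u=1+\frac12(Mx_1^2+M^{-1}x_2^2+x_3^2+\dots+x_n^2)$. Both functions solve $\det D^2u=1$, and $u\ge v$ on $S^v_1(0)$. We have $(u-v)(0)=1$, while $\sup_{S^v_{1/2}(0)}(u-v)\to\infty$ as $M\to\infty$. So Theorem \ref{thm:harnack}(i) fails with $\delta=1$.
\end{Example}

\begin{Example}\label{ex:pog}
For $n\ge3$, Pogorelov's function $v=|x'|^{2-2/n}\zeta(x_n)$ solves $\det D^2v=1$ near the origin, for a suitable smooth $\zeta>0$. So does $u=2^{2/n}v(x',x_n/2)$. Near the origin $u\ge v$, with equality exactly on the axis $x'=0$. Here $T_v=\nabla v^*$ is discontinuous at $0$. Hence one cannot drop the strict convexity in Theorem \ref{thm:smp}, or the regularity of $T_v$ in Theorem \ref{thm:main}. Further examples of this kind are given in \cite{JT}.
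\end{Example}

\begin{thebibliography}{99}

\bibitem{C1} L. A. Caffarelli, \emph{A localization property of viscosity solutions to the Monge-Amp\`ere equation and their strict convexity}, Ann. of Math. 131 (1990), 129--134.

\bibitem{C2} L. A. Caffarelli, \emph{Some regularity properties of solutions of Monge Amp\`ere equation}, Comm. Pure Appl. Math. 44 (1991), 965--969.

\bibitem{CG} L. A. Caffarelli and C. E. Guti\'errez, \emph{Properties of the solutions of the linearized Monge-Amp\`ere equation}, Amer. J. Math. 119 (1997), 423--465.

\bibitem{CL} L. A. Caffarelli and Y. Y. Li, \emph{A Liouville theorem for solutions of the Monge-Amp\`ere equation with periodic data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004), 97--120.

\bibitem{CW} K.-S. Chou and X.-J. Wang, \emph{Entire solutions of the Monge-Amp\`ere equation}, Comm. Pure Appl. Math. 49 (1996), 529--539.

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Harmonic functions on manifolds}, Ann. of Math. 146 (1997), 725--747.

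\bibitem{CGLWZ} G. Cui, C. Gu, N. Q. Le, L. Wang and B. Zhou, \emph{Global H\"older estimates for linearized Monge-Amp\`ere equations in divergence form with applications to dual semigeostrophic equations and periodic homogenization}, arXiv:2610.02071.

\bibitem{DF} G. De Philippis and A. Figalli, \emph{Partial regularity for optimal transport maps}, Publ. Math. Inst. Hautes \'Etudes Sci. 121 (2015), 81--112.

\bibitem{FKM} A. Figalli, Y.-H. Kim and R. J. McCann, \emph{H\"older continuity and injectivity of optimal maps}, Arch. Ration. Mech. Anal. 209 (2013), 747--795.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{GK} N. Guillen and J. Kitagawa, \emph{Pointwise estimates and regularity in geometric optics and other generated Jacobian equations}, Comm. Pure Appl. Math. 70 (2017), 1146--1220.

\bibitem{G} C. E. Guti\'errez, \emph{The Monge-Amp\`ere Equation}, 2nd ed., Birkh\"auser, 2016.

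\bibitem{GH} C. E. Guti\'errez and Q. Huang, \emph{Geometric properties of the sections of solutions to the Monge-Amp\`ere equation}, Trans. Amer. Math. Soc. 352 (2000), 4381--4396.

\bibitem{JT} H. Jian and X. Tu, \emph{Strong maximum principle for generalized solutions to equations of the Monge-Amp\`ere type}, arXiv preprint, April 2024.

\bibitem{JLTT} T. Jin, Y. Y. Li, H. V. Tran and X. Tu, \emph{A Liouville theorem for convex functions with periodic Monge-Amp\`ere measure}, arXiv:2511.15021.

\bibitem{LL} Y. Y. Li and S. Lu, \emph{Monge-Amp\`ere equation with bounded periodic data}, arXiv:1906.02800.

\bibitem{Lo} G. Loeper, \emph{On the regularity of the polar factorization for time dependent maps}, Calc. Var. Partial Differential Equations 22 (2005), 343--374.

\bibitem{Ma} V. Maz'ya, \emph{Sobolev Spaces}, 2nd ed., Springer, 2011.

\bibitem{Mc} R. J. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. 80 (1995), 309--323.

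\bibitem{Mo} C. Mooney, \emph{Partial regularity for singular solutions to the Monge-Amp\`ere equation}, Comm. Pure Appl. Math. 68 (2015), 1066--1084.

\bibitem{O} V. Oliker, \emph{Embedding $S^n$ into $\R^{n+1}$ with given integral Gauss curvature and optimal mass transport on $S^n$}, Adv. Math. 213 (2007), 600--620.

\bibitem{RW} A. Rakshit and D. Wu, \emph{Geometric viewpoint of $L^\infty$ estimates for linearized Monge-Amp\`ere equations}, arXiv:2610.23848.

\bibitem{R} C. Rankin, \emph{Distinct solutions to generated Jacobian equations cannot intersect}, arXiv:2002.04178.

\bibitem{T1} N. S. Trudinger, \emph{On the regularity of generalized solutions of linear, non-uniformly elliptic equations}, Arch. Ration. Mech. Anal. 42 (1971), 50--62.

\bibitem{T2} N. S. Trudinger, \emph{On the local theory of prescribed Jacobian equations}, Discrete Contin. Dyn. Syst. 34 (2014), 1663--1681.

\bibitem{W} X.-J. Wang, \emph{Some counterexamples to the regularity of Monge-Amp\`ere equations}, Proc. Amer. Math. Soc. 123 (1995), 841--845.

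\end{thebibliography}

\end{document}
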